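\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Vb}{\overline{V}^{\,ss}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{REDUCTIONS OF TRIANGULINE GALOIS REPRESENTATIONS OF ARBITRARY SLOPE AND WEIGHT}
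\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For primes $p\ge5$, we give a closed formula for the semisimplified mod $p$ reduction of every irreducible two-dimensional trianguline representation of the Galois group of $\Q_p$. There is no condition on the slope or on the $p$-adic weight. The crystalline representations of slope $2$, including the weights $k\equiv6\bmod(p-1)$ left open by Ghate and Majumder, are a special case. The proof compares Fredholm determinants with two explicit series by means of a maximum principle.
\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p\ge5$. In this paper we compute, up to semisimplification, the mod $p$ reductions of all irreducible two-dimensional trianguline representations of $G_{\Q_p}$.

For the crystalline representations $V_{k,a_p}$, the answer has been found one range at a time. It is known for small weights \cite{Edi92,Bre03}, for slopes that are large compared with $k$ \cite{BLZ04}, and for slopes less than $2$ \cite{BG09,BG13,BGR18,BG15,GR25}. Ghate and Majumder \cite{GM26} recently treated slope $2$, for $k\ge3p+4$ and $k\not\equiv6\bmod(p-1)$. There are partial results for larger slopes below $p$ \cite{NP25,Ars21,BGV26}, and Ghate \cite{Gha22} proved his zig-zag conjecture for weights $p$-adically close to a small exceptional weight. Arsovski \cite{Ars17} studied crystabelline representations of small slope.

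From the opposite side, Liu--Truong--Xiao--Zhao \cite{LTXZ23} proved the ghost conjecture of Bergdall--Pollack \cite{BP19} for $p\ge11$ and sufficiently generic reducible residual representations; see \cite{Wan26} for non-generic ones. This gives the slopes of the trianguline lifts of such a representation. It does not say which representations of a given slope are lifts.

We work with the whole trianguline family, most of whose members are not de Rham up to twist. Let $v$ be the valuation with $v(p)=1$. We use $\omega$, $\ind(\omega_2^a)$ and $\mu_x$ as in \cite{GM26}. Thus $\ind(\omega_2^a)$ has determinant $\omega^a$, and $\mu_x$ is the unramified character with value $x$ at $p$, that is, at geometric Frobenius.

Let $\kappa:\Z_p^\times\to\overline\Q_p^\times$ be a continuous character, extended by $\kappa(p)=1$, and put $h=\log\kappa(1+p)/\log(1+p)$. Let $\alpha\in\overline\Q_p^\times$ with $v(\alpha)>0$. If $h$ is a positive integer, assume $v(\alpha)\le h$. By \cite{Col08}, a non-split extension of $(\varphi,\Gamma)$-modules
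\[
0\to\mathcal R(\mu_\alpha\kappa)\to D\to\mathcal R(\mu_{1/\alpha})\to0
\]
comes from a Galois representation $V(\kappa,\alpha)$, and every irreducible two-dimensional trianguline representation is a twist of one of these. The extension is unique unless $\kappa=x^h$ on $\Z_p^\times$ and $\alpha^2=p^{h-1}$. At such a \emph{Steinberg pair} the representations are semistable, and there is one for each tangent direction to the space of pairs $(\kappa,\alpha)$. We have $V_{k,a_p}=V(x^{k-1},\alpha)$ when $a_p=\alpha+p^{k-1}/\alpha$.

Define $h_*\in\{1,\dots,p-1\}$ by $\kappa|_{\mu_{p-1}}=x^{h_*}$. Consider the pairs of integers
\[
\bn=(n_1,n_2),\qquad 1\le n_1\le n_2\le p-1,\qquad n_1+n_2\equiv h_*\bmod(p-1).
\]
Given $\bn$, define $n_i$ for all $i\in\Z$ by $n_{i+2}=n_i+p-1$. For positive integers $i\neq i'$ and a variable $s$, put
\[
c_i=p^{n_i}\binom{s-i}{n_i}\Big/\binom{p(s-i)+n_{i+1}}{n_i},\qquad
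\beta_{ii'}=\begin{cases}2/(i-i'),&i\equiv i'\bmod2,\\ s-(i+i'-1)/2,&i\not\equiv i'\bmod 2.\end{cases}
\]
For a finite set $S$ of positive integers, put
\[
W_S=\prod_{i\in S}\Big(c_i\prod_{1\le i'<i,\ i'\notin S}\beta_{ii'}^2\Big).
\]
Let $A=1+c_1c_2t^2+\cdots$ be the sum of $W_St^{|S|}$ over the sets with equally many odd and even elements. Let $B=c_1t+\cdots$ be the same sum over the sets with one more odd element than even elements. Put
\[
w=\kappa(1+p)(1+p)^{p-1-n_1-n_2}-1.
\]
If $v(w)\ge1$, define $s$ by $h=n_1+n_2+(p-1)(s-1)$. If $v(w)<1$, put $s=-w/p$, and keep only the sets $S=\{1,\dots,m\}$, $m\ge0$, in $A$ and $B$. In both cases take $t=1/\alpha$ and set
\[
z_\bn=A/B\in\mathbb P^1(\overline\Q_p).
\]

\begin{theorem}\label{main}
Let $p\ge5$ and $V=V(\kappa,\alpha)$. Each $z_\bn$ is well defined (at a Steinberg pair, as a limit along the direction attached to $V$), and $\Vb$ is as follows.

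\smallskip\noindent\textbf{Case 1:} Some $\bn$ with $n_1<n_2$ has $v(z_\bn)=0$. Then
\[
\Vb\cong\mu_\lambda\cdot\omega^{n_2}\oplus\mu_{\lambda^{-1}}\cdot\omega^{n_1},\qquad\lambda=\overline{z_\bn}.
\]
\noindent\textbf{Case 2:} Some $\bn$ with $n_1=n_2$ has $v(z_\bn)\ge0$. Then
\[
\Vb\cong\mu_\lambda\cdot\omega^{n_1}\oplus\mu_{\lambda^{-1}}\cdot\omega^{n_1},\qquad\lambda+\lambda^{-1}=\overline{z_\bn}.
\]
\noindent\textbf{Case 3:} Neither of the above holds. Then
\[
\Vb\cong\begin{cases}\ind(\omega_2^{h_*}),&\text{if }v(z_\bn)<0\text{ for all }\bn,\\
\ind(\omega_2^{n_2+pn_1}),&\text{if $\bn$ minimizes $n_2-n_1$ among the pairs with }v(z_\bn)>0.\end{cases}
\]
\end{theorem}

For small slopes only the first terms matter.

\begin{cor}\label{small}
If $v(w)\ge1$ and $v(\alpha)\le\frac{p-1}2$, then Theorem~\ref{main} holds with $z_\bn$ replaced by $\alpha/c_1+c_2/\alpha$.
\end{cor}

This covers slope $2$ in every weight. For instance, let $v(a_p)=2$ and $k=6+(p-1)y$ with $y\ge1$, which is the class omitted in \cite{GM26}. Put
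\begin{align*}
z_1&=\frac{(py+4)a_p}{py}+\frac{p^3(y-1)(y-2)(y-3)(y-4)}{y(py-1)(py-2)(py-3)a_p},\\
z_2&=\frac{(py+2)(py+3)a_p}{p^2y(y-1)}+\frac{p^2(y-1)(y-2)(y-3)}{y(p^2y^2-1)a_p}.
\end{align*}
Then
\begin{equation}\label{slope2}
\Vb_{k,a_p}\cong\begin{cases}
\ind(\omega_2^5),&\text{if }v(z_1)<0\text{ and }v(z_2)<0,\\
\mu_{\bar z_1}\cdot\omega^4\oplus\mu_{\bar z_1^{-1}}\cdot\omega,&\text{if }v(z_1)=0,\\
\ind(\omega_2^{p+4}),&\text{if }v(z_2)<0<v(z_1),\\
\mu_{\bar z_2}\cdot\omega^3\oplus\mu_{\bar z_2^{-1}}\cdot\omega^2,&\text{if }v(z_2)=0,\\
\ind(\omega_2^{2p+3}),&\text{if }v(z_2)>0.\end{cases}
\end{equation}

Like \cite{GM26}, we use the compatibility of the $p$-adic and mod $p$ Local Langlands Correspondences, but we never compute in the lattice. Instead we map the principal series to Banach representations whose mod $p$ socle is known. Such a map exists when a Fredholm determinant vanishes (Section~\ref{basics}). The main task is to show that this determinant is close to a combination of $A$ and $B$. Far from the integer weights, this follows from estimates on minors (Sections~\ref{fredholm} and~\ref{boundary}). Near the integer weights there is heavy cancellation, and we carry the estimate inward by an argument of Phragm\'en--Lindel\"of type (Section~\ref{centre}). The theorem is deduced in Section~\ref{proofmain}. Our estimates do not suffice for $p=2,3$, and we do not treat these primes.

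Several ingredients are borrowed. The Banach representations are built as in Pa\v sk\=unas \cite{Pas10}. The products $c_1\cdots c_m$ are, up to units, coefficients of ghost series \cite{BP19}. The comparison of Mahler and power bases and the corank argument in Section~\ref{fredholm} are adapted from \cite{LTXZ23}, although we do not use the ghost conjecture. The shape of $W_S$ is modelled on Nekrasov's partition function \cite{Nek03}.

\section{Basics}\label{basics}

\subsection{The Local Langlands Correspondence}
Let $G=\mathrm{GL}_2(\Q_p)$ and $K=\mathrm{GL}_2(\Z_p)$. Let $I$ be the upper Iwahori subgroup, $I_1$ its pro-$p$ radical, $\Delta\subset I$ the diagonal Teichm\"uller matrices, and $Z_1$ the scalars in $1+p\Z_p$. Put
\[
\Pi=\mat01p0,\qquad\eta_k=\mat1k0p,\qquad\Xi=\sum_{k=0}^{p-1}\eta_k^{-1}\Pi=\sum_{k=0}^{p-1}\mat{-k}110.
\]
Let $\pi(a,\lambda,\omega^b)$ be the cokernel of $T-\lambda$ on the compact induction of the mod $p$ weight $\Sym^a\otimes\det^b$, with $p$ acting trivially. For $a\ge1$, the operator $T$ acts on highest weight vectors as $\Xi\Pi$. Breuil's injective correspondence $LL$ \cite{Bre03} is
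\begin{align*}
\ind(\omega_2^{a+1})\otimes\omega^b&\longmapsto\pi(a,0,\omega^b)\cong\pi(p-1-a,0,\omega^{a+b}),\\
(\mu_\lambda\omega^{a+1}\oplus\mu_{\lambda^{-1}})\otimes\omega^b&\longmapsto\pi(a,\lambda,\omega^b)^{ss}\oplus\pi([p-3-a],\lambda^{-1},\omega^{a+b+1})^{ss},
\end{align*}
where $[\,\cdot\,]$ is the residue in $\{0,\dots,p-2\}$ modulo $p-1$.

Put $\kappa'(x)=\kappa(x)/x$ on $\Z_p^\times$ and $\kappa'(p)=1$. Let $\xi$ be the character of $\Q_p^\times$ that is trivial on $p$ and on $\mu_{p-1}$, with $\xi^2\kappa'=1$ on $1+p\Z_p$. Its reduction is trivial. The nonsingular integral matrices $g$ with $p\nmid g_{11}$ and $p\mid g_{21}$ act on functions on $\Z_p$ by
\begin{equation}\label{action}
(gf)(X)=\xi(\det g)\,\kappa'(g_{11}+g_{21}X)\,f\Big(\frac{g_{12}+g_{22}X}{g_{11}+g_{21}X}\Big).
\end{equation}
With $\xi\mu_{1/\alpha}$ and $\kappa'\mu_{\alpha^2}$ in place of $\xi$ and $\kappa'$, the same formula defines the principal series of $G$ attached to $V(\kappa,\alpha)\otimes\xi$. We use three known results.

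\begin{enumerate}
\item[(F1)] Let $h\notin\Z$. Take the principal series of class $\mathcal C^{v(\alpha)}$, modulo the closed $G$-span of the $X^i$ with $0\le i<v(\alpha)$. This is a unitary Banach representation \cite{Col10}. Its reduction has finite length, with semisimplification $LL(\Vb)$ \cite{Ber10}.
\item[(F2)] On the space of pairs $(\kappa,\alpha)$ blown up at the Steinberg pairs, $\Vb$ is locally constant. This follows from \cite[Prop.~3.9]{Che13} and \cite[Thm.~0.2]{KL10}; see \cite[\S1]{CGY21}.
\item[(F3)] The coefficient of $\binom Xm$ in $g\binom Xn$ lies in the ideal $(p,w)^{\max(0,m-n)}$ of $\Z_p[[w]]$. If $p\mid g_{22}$, it lies in $(p,w)^{\max(0,m-\lfloor n/p\rfloor)}$ \cite[Prop.~3.14]{LWX17}.
\end{enumerate}

\subsection{Hecke operator $U$}\label{hecke}
Let $\chi_d$ be the character $\diag(t_1,t_2)\mapsto t_1^{h_*-1-d}t_2^d$ by which $\Delta$ acts on $X^d$. Consider the weights
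\[
\sigma=\Sym^a\otimes{\det}^b,\qquad\sigma'=\Sym^{p-1-a}\otimes{\det}^{a+b},
\]
with $0\le a\le p-2$ and $a+2b\equiv h_*-1\bmod(p-1)$. Let $\cJ_\sigma$ be a direct summand of $\mathcal C(K/Z_1,\Z_p)$ whose reduction is an injective envelope of $\sigma$. Let $\cH$ be $\cJ_\sigma\oplus\cJ_{\sigma'}$ or, if $a\ge1$, just $\cJ_\sigma$. We freely extend scalars to the integers $\cO$ of a finite extension of $\Q_p$. By injectivity,
\[
\cH|_I\cong\{F:I/Z_1\to L\text{ continuous}:\ F(\delta g)=\delta F(g)\text{ for }\delta\in\Delta\},
\]
where $L$ is the $\Delta$-module lifting $\bar L=\bar\cH^{I_1}$. By Frobenius reciprocity, each summand of $\cH$ contributes $\chi_b\oplus\chi_{a+b}$ to $L$ if $a\ge1$, and $\chi_b$ if $a=0$.

A \emph{test representation} is an extension of the $K$-action on $\cH$ to $G$, with $p$ acting trivially. Let $M$ be an involution of $L$ with $M\delta M=\Pi\delta\Pi^{-1}$ for $\delta\in\Delta$. The group $G$ is the amalgam of $K\Q_p^\times$ and the normalizer of $I$. So the rule $(\Pi F)(g)=MF(\Pi^{-1}g\Pi)$ defines a test representation. We define $\cH_{\sigma,\lambda}$ in this way.
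\begin{itemize}
\item If $a\ge1$, take $\cH=\cJ_\sigma$ and a basis $l,l'$ of $L$ with characters $\chi_b,\chi_{a+b}$. Then $\bar l$ spans $\sigma^{I_1}$ and $\Xi\bar l=0$. The vector $\bar l'$ generates a principal series of $K$ with socle $\sigma$, so we may assume $\Xi\bar l'=\bar l$. For $|\lambda|=1$, let $M$ exchange $l$ and $\lambda l'$.
\item If $a=0$, take $\cH=\cJ_\sigma\oplus\cJ_{\sigma'}$, with $\bar l\in\sigma'$ and $\bar l'\in\sigma$. Then $\Xi\bar l=\pm\bar l$ and $\Xi\bar l'=0$. For $|\lambda|\le1$, let $M$ exchange $l$ and $l'\pm\lambda l$, with the same sign.
\end{itemize}
In both cases $\Xi\Pi$ maps $\bar L$ into the line spanned by $\bar l$, and $\Xi\Pi\bar l=\bar\lambda\bar l$.

Choose $\varpi$ with $0<v(\varpi)\le\min(1,v(w))/p$. Let $\cA$ be the Banach space with orthonormal basis $\varpi^n\binom Xn$. It consists of locally analytic functions and contains the Tate algebra. By (F3) it is stable under \eqref{action}. Given a test representation, evaluation at $1$ identifies $\Hom_I(\cA,\cH[1/p])$ with $\Hom_\Delta(\cA,L[1/p])$. On this space put
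\[
(U\phi)(f)=\sum_{k=0}^{p-1}\eta_k^{-1}\phi(\eta_kf).
\]
The map $F\mapsto(\eta_k^{-1}F)(1)$ is integration against a matrix of $\cO$-valued measures on $I$. So $U$ is the transpose of a matrix of integrals of the operators $g\eta_k$, $g\in I$. This matrix satisfies the second estimate of (F3), and is therefore compact. Its Fredholm determinant $\det(1+tU)$ has coefficients in $\cO[[w]]$. For the test representations defined by an involution $M$, it is analytic in $M$, since $U$ is linear in $M$.

\begin{prop}\label{link}
Let $\cH$ be a test representation, $h\notin\Z$ and $v(\alpha)>0$. If $\det(1-U/\alpha)=0$, then some irreducible subrepresentation of $\bar\cH$ is a constituent of $LL(\Vb)$.
\end{prop}

\begin{proof}
There is $\phi\ne0$ with $U\phi=\alpha\phi$. Cut $\mathbb P^1(\Q_p)$ into small discs. This writes any vector of the locally analytic principal series as a finite sum $\sum gf_g$, with $f_g\in\cA$ extended by zero. Put $\Phi(\sum gf_g)=\sum g\phi(f_g)$. The $I$-equivariance of $\phi$ makes this independent of the choice of $g$ for each disc. The relation $U\phi=\alpha\phi$ says that it is unchanged when a disc is cut into $p$ subdiscs. So $\Phi$ is a nonzero continuous $G$-map to $\cH[1/p]$.

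As $\cH[1/p]$ is unitary, $\Phi$ sends the function $(X-x)^i$ on $x+p^n\Z_p$ to a vector of norm $O(|p^{ni}\alpha^{-n}|)$. By the theorem of Amice--V\'elu and Vishik, $\Phi$ extends to functions of class $\mathcal C^{v(\alpha)}$. It kills $X^i$ for $i<v(\alpha)$, because $\eta_0$ acts on $X^i$ by the non-unit $p^i/\alpha$. Hence $\Phi$ factors through the representation in (F1). After scaling, it has nonzero reduction. Take an irreducible subrepresentation of the image of this reduction.
\end{proof}

If $a\ge1$ and $\cH=\cH_{\sigma,\lambda}$, that subrepresentation contains $\sigma$. So it is $\pi(a,\bar\lambda,\omega^b)$, and
\begin{equation}\label{conclusion}
\Vb\cong(\mu_{\bar\lambda}\omega^{a+1}\oplus\mu_{\bar\lambda^{-1}})\otimes\omega^b.
\end{equation}

\subsection{Useful lemmas}
Fix $\bn$. The region $v(w)\ge1$ is the disc $|s|\le1$, and $w\equiv-ps\bmod p^2\Z_p\langle s\rangle$. Let $\bv$ be the Gauss valuation in $s$. Constants in $O(\cdot)$ depend only on $p$ from now on. Put
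\[
g_m=c_1\cdots c_m,\qquad e_i=n_i-\lfloor n_{i+1}/p\rfloor,\qquad\gamma_m=e_1+\dots+e_m.
\]
Then $e_1=n_1$, $e_2=n_2-1$, and
\begin{equation}\label{eineq}
e_{i+2}\ge e_i+p-2,\qquad e_{i+1}\ge e_i-1+(n_{i+1}-n_i).
\end{equation}
Let $j\ge1$ be an integer. At $s=j$ we have $\kappa=x^{h_j}$, where $h_j=n_j+n_{j+1}$. Put
\[
D_j=\#\{1\le i\le j:\ i+n_i>j\}\ge1.
\]
We call $i$ and $2j+1-i$ \emph{partners} at $j$. The $D_j$ pairs of partners in $(j-D_j,j+D_j]$ are \emph{inner}. The two points with $s=j$ and $t^2=p^{1-h_j}$ are the \emph{base points} over $j$.

\begin{lemma}\label{ghost}
Up to a unit of $\Z_p[[ps]]$, we have $g_m=\prod_{j\ge1}(p(s-j))^{\max(0,D_j-|m-j|)}$, a product of $\gamma_m$ factors. If $\{i,i'\}$ is an inner pair at $j$, then $(c_ic_{i'})(j)=-p^{h_j-1}$.
\end{lemma}

\begin{proof}
Since $0\le n_{i+1}-n_i<p$, up to such a unit we have
\begin{equation}\label{ci}
c_i=\prod_{j=i}^{i+n_i-1}p(s-j)\Big/\prod_{j=i-\lfloor n_{i+1}/p\rfloor}^{i-1}p(s-j).
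\end{equation}
If $i+i'=2j+1$ and $i'>j$, then $n_{i'+1}=n_i+(p-1)(i'-j)$. So $c_{i'}$ has a pole at $j$ exactly when $i+n_i>j$. This forces $i\ge1$, and says that $c_i$ vanishes at $j$. The first claim follows.

For the second, put $k=j-i\geq0$, $n=n_i$, $n'=n_{i'}$ and $s=j+\varepsilon$. Then
\[
c_i=p^n\binom{k+\varepsilon}n\Big/\binom{k+n'+p\varepsilon}n,\qquad
c_{i'}=p^{n'}\binom{-k-1+\varepsilon}{n'}\Big/\binom{n-k-1+p\varepsilon}{n'}.
\]
For integers $0\le x<y$ we have $\binom{x+\varepsilon}y\sim(-1)^{y-x-1}\varepsilon\,x!(y-x-1)!/y!$. On substituting, all factorials cancel and $-p^{n+n'-1}$ remains.
\end{proof}

\begin{lemma}\label{trop}
Let $\theta>0$, $v(f_m)=\theta\gamma_m$ for $m\ge0$, and $v(\alpha)>0$. Let $\mathcal M$ be the larger of the absolute values of the even and odd parts of $\sum f_m\alpha^{-m}$. Then $\mathcal M\ge p^{-\theta/2}\max_m|f_m\alpha^{-m}|$. If $n_2=p-1$, then also $|\alpha|\le\max(|\alpha|,p^{-\theta/2})\mathcal M$.
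\end{lemma}

\begin{proof}
Put $\varphi(m)=\gamma_m-mv(\alpha)/\theta$. By \eqref{eineq}, $\varphi(m+2)-\varphi(m)$ is strictly increasing in $m$. The first claim is clear unless $\varphi$ is minimal at both $m$ and $m+2$. In that case $m+1$ is the unique minimizer in its parity class, and $\varphi(m+1)-\varphi(m)=(e_{m+1}-e_{m+2})/2\le\frac12$.

If $n_2=p-1$, then all $e_i\ge1$. So $\mathcal M=1$ when $v(\alpha)<\theta$. Otherwise $|\alpha|\le p^{-\theta}\le p^{-\theta/2}\mathcal M$.
\end{proof}

We need some notation for finite sets $S$ of integers $\ge i_0$. Here $i_0\in\{0,1\}$, and $i_0=1$ for the sets occurring in $A$ and $B$.
\begin{itemize}
\item Put $m(S)=|S|+i_0-1$ and $S_m=\{i_0,\dots,m\}$.
\item Let $S^\circ$ have as many odd and as many even elements as $S$, all as small as possible. Put $E(S)=\frac12(\sum_Si-\sum_{S^\circ}i)$.
\item Put $\hat S=S\cup\Z_{<i_0}$. Let $\mathrm{in}_j$ and $\mathrm{out}_j$ count the pairs of partners at $j$ contained in $\hat S$ and disjoint from $\hat S$. Then $\mathrm{in}_j-\mathrm{out}_j=m(S)-j$.
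\item An analytic function on $|s|\le1$ is \emph{adapted to $S$} if it vanishes at each $j\ge1$ to order at least $D_j-\mathrm{in}_j-\mathrm{out}_j$.
\end{itemize}

\begin{lemma}\label{toy}
Let $S$ occur in $A$ or $B$, and put $m=|S|$, $E=E(S)$. Then $W_S$ is adapted to $S$, and
\[
\bv(W_S)\ge\gamma_m+(p-2)E-2v(E!)\ge\gamma_m+\tfrac52E.
\]
The series $A$ and $B$ converge for $|s|\le1$ and all $t$. They vanish to order at least $D_j$ at the base points over $j$.
\end{lemma}

\begin{proof}
An inner pair at $j$ with exactly one member in $S$ contributes a simple zero to $W_S$. (If it is the larger member, $\beta^2$ gives a double zero and $c$ a simple pole.) The other inner pairs contribute nothing, and there are no other poles. So $W_S$ is adapted to $S$.

The numbers $(i-i')/2$, with $i\in S$, $i'\notin S$ and $1\le i'<i$ of equal parity, are the hook lengths of two partitions of total size $E$. Their product divides $E!$. Together with \eqref{eineq}, this gives the estimate and the convergence.

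Fix $j$, and a set $S$ that contains no inner pair. Let $\mathcal Q$ be the set of inner pairs disjoint from $S$. Then $W_S$ vanishes at $j$ to order at least $D_j-|\mathcal Q|$. If $i,i'$ are partners and $k\ne i$ has the parity of $i$, then
\[
\beta_{ik}\beta_{i'k}=1+2(s-j)/(i-k).
\]
Replacing $k$ by its partner changes the sign of the second term. By this identity and Lemma~\ref{ghost}, adding a subset $Q\subset\mathcal Q$ to $S$ multiplies $W_St^{|S|}$ by
\[
\prod_{q\in Q}y_q\prod_{\{q,q'\}\subset Q}(1+y_{qq'}),
\]
where $y_q=-1$ at the base points and $y_{qq'}=O((s-j)^2)$.

Expand the second product as a sum over graphs on $\mathcal Q$, and then sum over $Q$. Each edge gives a double zero and covers two vertices. Each uncovered vertex gives a factor $1+y_q$. So the sum vanishes to order at least $|\mathcal Q|$. Now sum over $S$.
\end{proof}

Let $s\notin\Z$, put $v_j=v(s-j)$, and fix $N$. To each $N+q\in\hat S$ with $q\ge1$, attach the \emph{height} $q$ and the \emph{cost} $2(v_N+\dots+v_{N+q-1})$. To each $N+1-q\notin\hat S$ with $q\ge1$, attach the height $q$ and the cost $2(v_{N+1-q}+\dots+v_N)$. We write $\sum_q$ for a sum over these heights, with multiplicity.

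\begin{lemma}\label{loss}
Let $f$ be adapted to $S$, and put $m=m(S)$.
\begin{enumerate}
\item[(i)] If $N\ge1$ and $C$ is the total cost, then
\[
v(f(s))\ge\bv(f)+\big(v(g_N(s))-\gamma_N\big)+(m-N)\big(v(c_N(s))-e_N\big)-C.
\]
\item[(ii)] Suppose that $m\geq0$ and $\bv(f)\ge\gamma_m-1+\sum_q(\frac54q-2)$, with heights taken for $N=m$. If $R\ge1$ and $v_j\le R$ for all $j$, then $v(f(s))\ge v(g_m(s))-O(R^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge N$, the order of $f$ at $j$ is at least $\max(0,D_j-j+m)-2\,\mathrm{in}_j$. For $j<N$, it is at least $\max(0,D_j+j-m)-2\,\mathrm{out}_j$. In both cases the first term is convex in $m$, and equals $\mathrm{ord}_jg_m$ for $m=N-1,N$. So it is at least $\mathrm{ord}_jg_N+(m-N)\,\mathrm{ord}_jc_N$. Also $\mathrm{in}_j$ is at most the number of elements of $\hat S$ greater than $j$, and $\mathrm{out}_j$ is at most the number of integers $\le j$ outside $\hat S$. Multiplying by $v_j$ and summing gives (i).

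In (ii) we may assume $m\ge1$. A sum of $q$ consecutive $v_j$ is at most $q/(p-1)+R$. So each height contributes at least $\frac34q-2-2R$. Each value of $q$ occurs at most twice.
\end{proof}

Part (ii) applies to $W_S$, since $2E(S)=\sum_q(q-\frac12)$ when $S^\circ=S_m$.

\section{The Fredholm determinant}\label{fredholm}

Fix $\bn$, and choose $\epsilon\in\{1,2\}$ such that $a=n_{\epsilon+1}-n_\epsilon-1\ge0$. Put $b=n_\epsilon$ and $\sigma(\bn,\epsilon)=\Sym^a\otimes\det^b$. Let $\lambda$ be a root of unity of order prime to $p$. We take $\cO=\Z_p[\lambda]$ and $\cH=\cH_{\sigma(\bn,\epsilon),\lambda}$. Put $i_0=0$ if $\epsilon=2$ and $n_2=p-1$, and $i_0=1$ otherwise. Finally put
\[
f(\lambda)=\begin{cases}\lambda,&\epsilon=1,\\ \lambda^{-1},&\epsilon=2,\ n_1<n_2,\\ \lambda+\lambda^{-1},&\epsilon=2,\ n_1=n_2.\end{cases}
\]

\begin{theorem}\label{compare}
Let $v(\alpha)>0$, and suppose that $(\kappa,\alpha)$ is not a base point. Then
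\[
\big|(-\lambda/\alpha)^{i_0-1}\det(1-U/\alpha)-(A-f(\lambda)B)\big|<\max(|A|,|B|).
\]
Moreover, $A/B$ extends analytically to the blow-up of the base points.
\end{theorem}

This section collects the facts about $U$ that we need. The proof is completed in the next two sections.

Put $d_i=n_i$ if $i\equiv\epsilon\bmod2$, and $d_i=n_i-1$ otherwise. The $d_i$ are nondecreasing, and $d_i\ge0$ exactly when $i\ge i_0$. Pair $X^{d_i}/d_i!$ with $l$ if $i\equiv\epsilon$, and with $Ml$ otherwise. For $|s|\le1$, this gives a matrix $(U_{ii'})_{i,i'\ge i_0}$ for $U$, oriented as in (F3). Let $U_S$ be its principal minors, and set
\[
\tau(t)=\sum_SU_St^{m(S)}.
\]
Put $\ell_i=d_i-\lfloor d_i/p\rfloor$ and $\ell(S)=\sum_S\ell_i$. The $\ell_i$ are nondecreasing, and $\ell_{i+2}-\ell_i\in\{p-2,p-1\}$. For $i\not\equiv\epsilon$ we have $e_i+e_{i+1}=\ell_i+\ell_{i+1}$ and $\ell_{i+1}-e_{i+1}\in\{0,1\}$. Hence
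\begin{equation}\label{slop}
\gamma_m-1\le\ell(S_m)\le\gamma_m,\qquad\text{and}\qquad\ell(S_m)=\gamma_m\ \text{ if }m\equiv\epsilon\bmod 2.
\end{equation}

\begin{lemma}\label{gauss}
We have $\bv(U_S)\ge\ell(S^\circ)+(p-2)E(S)$. The sum of the $U_S$ with a given $S^\circ$ lies in $\cO[[w]]$, and $\tau(t)=t^{i_0-1}\det(1+tU)$. This holds for every test representation on the same $K$-module.
\end{lemma}

\begin{proof}
Let $b_n$ be the projection of $\binom Xn$ to the $\chi_n$-eigenspace. The $b_n$ differ from the Mahler basis by an integral unitriangular matrix, so (F3) holds for them too. The coefficient of $X^k/k!$ in $b_n$ is zero unless $k\le n$ and $k\equiv n\bmod(p-1)$. In that case it is the coefficient of $Y^n$ in $\log(1+Y)^k$, so its valuation is at least $-(n-k)/(p-1)$. The inverse matrix obeys the same bound.

By Cauchy--Binet, $U_S$ is a combination of minors in the basis $b_n$, with rows $S'$ and columns $S''$, where $S''\le S\le S'$ in each parity class. By (F3), such a minor has Gauss valuation at least $\ell(S^\circ)+(p-1)E(S')-E(S'')$. Its coefficient has valuation at least $E(S'')-E(S')$. The total is at least $\ell(S^\circ)+(p-2)E(S')$, which gives the estimate.

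This bound also allows us to sum over $S$ first. The result is the corresponding sum of principal minors in the basis $b_n$.
\end{proof}

We shall use the estimate in an additive form. Fix $N\ge i_0$. Define $\tilde\ell_i$ by $\tilde\ell_i=\ell_i$ for $i=N,N+1$ and $\tilde\ell_{i+2}=\tilde\ell_i+p-2$. Then $\ell_i\ge\tilde\ell_i$ for $i>N$, and $\ell_i\le\tilde\ell_i$ for $i\le N$. So $\bv(U_S)\ge\ell(S_N)+\sum_S\tilde\ell_i-\sum_{S_N}\tilde\ell_i$. In terms of heights,
\begin{equation}\label{additive}
\bv(U_S)\ge\ell(S_N)+(m(S)-N)\frac{\ell_N+\ell_{N+1}}2+\sum_q\frac{(p-2)(q-1)+\delta_q}2,
\end{equation}
where $\delta_q=\ell_{N+1}-\ell_N$ for odd $q$, and $\delta_q=p-2-(\ell_{N+1}-\ell_N)$ for even $q$. Note that $\delta_q\ge-1$.

\begin{lemma}\label{corank}
The minor $U_S$ is adapted to $S$. Let $j\ge1$, and let $y_i$ $(i\ge i_0)$ be scalars, almost all zero, such that $y_iy_{i'}=1$ for all partners $i,i'\ge i_0$ at $j$. Then $\sum_SU_St^{m(S)}\prod_{i\in S}y_i$ vanishes to order at least $D_j$ at the base points over $j$. So does $\tau$.
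\end{lemma}

\begin{proof}
Put $s=j$ and $r=h_j-1$. The polynomials of degree $\le r$ form a stable subspace, on which the action extends to the representation $W=\Sym^r\otimes(\xi\circ\det)$ of $G$. So $U$ is block triangular. Its first block is $U=\Xi\Pi^{-1}$ acting on $\Hom_I(W,\cH[1/p])$.

Partners satisfy $d_i+d_{i'}=r$. So this block is indexed by the $j+1-i_0$ pairs of partners $\ge i_0$. Since $\Pi X^d=p^{r-d}X^{r-d}$, the operator $\Pi^{-1}$ exchanges the basis lines of partners, and its square is $p^r$.

Now $1+\Xi$ is the trace from $I$ to $K$. Hence the rank of $U+\Pi^{-1}$ on the block is at most $\dim\Hom_K(W,\cH[1/p])$. This dimension is the multiplicity of $\sigma$ in $\Sym^r$ mod $p$, plus that of $\sigma'$ if $a=0$.

We read it off from the theta filtration \cite{Glo78}. The $d$-th graded piece has the constituents of the principal series induced from $\chi_d$ if $r-d(p+1)\ge p$. It is $\Sym^{r-d(p+1)}\otimes\det^d$ if $0\le r-d(p+1)<p$. So we must count the $i\equiv\epsilon$ with $h_j-(p+1)n_i\ge1$, and the $i\not\equiv\epsilon$ with $h_j-(p+1)n_i\ge0$. We have
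\[
h_j-(p+1)n_i=(n_{i+1}-n_i)+(p-1)(j-i-n_i),
\]
and $n_{i+1}-n_i$ is $a+1$ or $p-2-a$ respectively. Both conditions therefore say that $i+n_i\le j$. Thus the rank is at most $j+1-i_0-D_j$.

The submatrix of $\Pi^{-1}$ indexed by the elements of $S$ in the block has corank at least $j+1-i_0-\mathrm{in}_j-\mathrm{out}_j$. So the submatrix of $U$ indexed by $S$ has corank at least $D_j-\mathrm{in}_j-\mathrm{out}_j$. Similarly, at a base point $1-t\Pi^{-1}\diag(y_i)$ has corank $j+1-i_0$ on the block, so $1+tU\diag(y_i)$ has corank at least $D_j$. A determinant vanishes to order at least the corank. The claim for $\tau$ follows by taking a limit.
\end{proof}

By \eqref{slop} and \eqref{additive}, Lemma~\ref{loss}(ii) now applies to $U_S$ when $m(S)\ge0$.

Put $S_m'=S_{m-1}\cup\{m+1\}$. If $i_0=1$, we interpret $U_{S_0'}$ as $0$.

\begin{prop}\label{cong}
For $m\ge0$ we have $U_{S_m}=u_mg_m$ and $U_{S_m'}=u_m'g_m$ with $u_m,u_m'\in\cO\langle s\rangle$. Their reductions are constants that depend only on the parity of $m$, and
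\[
u_0+u_0'\equiv\lambda^{1-i_0},\qquad u_1+u_1'\equiv\lambda^{1-i_0}f(\lambda)\pmod p.
\]
If $a\ge1$, all $u_m$ are units. Every other $S$ with $m(S)=m$ has $\bv(U_S)\ge\gamma_m+2$.
\end{prop}

\begin{proof}
Any other $S$ has $E(S)\ge1$ or contains an index $\ge m+2$. So $\bv(U_S)\ge\ell(S_m)+p-2\ge\gamma_m+2$.

For $S_m$ and $S_m'$, one of $\mathrm{in}_j$ and $\mathrm{out}_j$ is zero for each $j$. So $u_m$ and $u'_m$ are analytic. By Lemma~\ref{gauss}, $u_mg_m$ is congruent modulo $p^{\gamma_m+2}$ to some $F\in\cO[[w]]$. For any such $F$, the reduction of $p^{-\bv(F)}F$ has degree at most $\bv(F)$ in $s$. The reduction of $p^{-\gamma_m}g_m$ has degree exactly $\gamma_m$. Hence $\bv(u_m)\ge0$ and $\bar u_m$ is constant. The same argument applies to $u_m'$.

In Lemma~\ref{corank}, take the coefficient of the Laurent monomial $\prod_{i\in S_{j-1}}y_i$. It is
\[
t^{j-1}g_{j-1}\big(u_{j-1}+u_{j+1}c_jc_{j+1}t^2\big).
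\]
Since $g_{j-1}$ has order $D_j-1$ at $j$, Lemma~\ref{ghost} gives $u_{j-1}(j)=u_{j+1}(j)$. In the same way, the monomial attached to $S_{j+1}'$ gives $u_{j-1}'(j)=u_{j+1}'(j)$.

It remains to evaluate the constants. We do so at $\kappa=x^{n_1}\omega^{n_2}$, where $h=n_1$ and $c_1=p^h$. At this weight, the polynomials of degree $<h$ form a stable subspace. In the basis $X^d$, row $i$ of $U$ is divisible by $p^{d_i}$.

Let $d\in\{0,h\}$, and let $l''\in L$ have character $\chi_d$. Let $\phi$ correspond to the map sending a function to $l''$ times its coefficient of $X^d$. Then $\phi$ kills lower degrees, and $\phi(X^d)$ reduces to $\bar l''\in\bar\cH^{I_1}$. Also $(U\phi)(X^d)=p^d\,\Xi\Pi\phi(X^d)$. So the block of $U$ in degree $d$ is $p^d$ times a lift of the action of $\Xi\Pi$ on the $\chi_d$-part of $\bar L$. This gives the following values modulo $p$.
\begin{itemize}
\item If $\epsilon=1$, then $u_0=1$, $u_0'=0$ and $u_1+u_1'=\lambda$. If also $a\ge1$, then $u_1'=0$.
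\item If $\epsilon=2$ and $i_0=1$, then $u_0=1$ and $u_0'=0$. We have $u_1'=\lambda$ if $n_1=n_2$, and $u_1'=0$ otherwise.
\item If $i_0=0$, then $u_0+u_0'=\lambda$. If also $a\ge1$, then $u_0'=0$. We have $u_1'=\lambda^2$ if $n_1=n_2$, and $u_1'=0$ otherwise.
\end{itemize}

We still need $u_1$ when $\epsilon=2$. Let $W=\Sym^{h-1}\otimes(\xi\circ\det)$. Let $\mathcal S$ be the subspace of $\Hom(W,\cH[1/p])$ on which $g\in I$ acts by $\omega^{n_2}(g_{11})$. It carries the block of $U$ in degrees $<h$, and $\mathcal S+\Pi\mathcal S$ has dimension $2$. On this plane $\det\Pi^{-1}=-p^{h-1}$.

If $i_0=0$, then $\mathcal S=\Pi\mathcal S$ contains exactly one $K$-fixed line, so $\Xi$ has eigenvalues $p$ and $-1$. Thus $U_{\{0,1\}}=p^h$ and $u_1\equiv1$.

If $i_0=1$, then $\Xi$ exchanges the lines $\mathcal S$ and $\Pi\mathcal S$, and $\Xi^2=p$ because $\omega^{n_2}\ne1$. So again $\Xi\Pi^{-1}$ has determinant $p^h$. On $\Pi\mathcal S$ it acts by a lift of $\bar\lambda$, by the computation above in degree $0$. Hence $u_1\equiv\lambda^{-1}$.
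\end{proof}

\section{The case $v(w)<1$}\label{boundary}

\begin{proof}[Proof of Theorem~\ref{compare} when $v(w)<1$]
For $m\ge0$, let $\tau_m\in\cO[[w]]$ be the coefficient of $t^m$ in $\lambda^{i_0-1}\tau$. Put $f_m=1$ for even $m$ and $f_m=f(\lambda)$ for odd $m$. By Lemma~\ref{ghost}, $g_m(-w/p)$ lies in $\Z_p[[w]]$. It is congruent to $g_m(s)$ modulo $p^{\gamma_m+1}\Z_p\langle s\rangle$. By Proposition~\ref{cong},
\[
\tau_m-f_m\,g_m(-w/p)\in\cO[[w]]\cap p^{\gamma_m+1}\cO\langle w/p\rangle=(p,w)^{\gamma_m+1}.
\]
Now specialize to $\theta=v(w)<1$. Then $g_m(-w/p)$ has valuation $\theta\gamma_m$, and the difference above has valuation at least $\theta(\gamma_m+1)$. If $i_0=0$, there is one more term $\lambda^{-1}t^{-1}$, and then $n_2=p-1$. Evaluate at $t=-1/\alpha$. By Lemma~\ref{trop}, all these errors are smaller than $\max(|A|,|B|)$.
\end{proof}

\section{The case $v(w)\ge1$}\label{centre}

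Fix $\bn$, and write $\alpha=1/t$. An \emph{error series} $\cE=\sum_{m\ge-1}\cE_mt^m$ is the even or odd part of $\lambda^{i_0-1}\tau-A-f(\lambda)B$, for some choice of $\epsilon$ and $\lambda$. We have shown the following.
\begin{enumerate}
\item[(E1)] $\cE$ vanishes to order at least $D_j$ at the base points over $j$.
\item[(E2)] $\bv(\cE_m)\ge\gamma_m+1$ for $m\ge0$. Also $|\cE_{-1}|\le1$, and $\cE_{-1}=0$ unless $n_2=p-1$.
\item[(E3)] If $R\ge1$ and $v_j\le R$ for all $j$, then $|\cE_m(s)|\le p^{O(R^2)}|g_m(s)|$ for $m\ge0$.
\end{enumerate}

In the rest of this section, $U$ and $\tau$ refer to one reference choice, with $a\ge1$ and $\lambda=1$. Such a choice exists because the two values of $n_{\epsilon+1}-n_\epsilon-1$ add up to $p-3$. Then $f(1)$ is a unit and $|U_{S_m}|=|g_m|$ everywhere. Put $\|\tau\|=\max(|\tau(t)|,|\tau(-t)|)$.

\begin{theorem}\label{PL}
If $|s|\le1$ and $v(\alpha)>0$, then every error series satisfies $|\cE|<\|\tau\|$ away from the base points.
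\end{theorem}

Let $\D$ be a closed disc of radius $p^{-R}$ in $|s|\le1$, with $R\ge0$ an integer. Call $s\in\D$ \emph{generic} if $v(s-j)\le R$ for all $j\in\Z$. This excludes finitely many residue classes of $\D$. The numbers $v_j$ are the same for all generic $s$. Call $N\ge1$ \emph{regular} for $\D$ if $N\equiv\epsilon\bmod2$, $\ell_{N+1}>\ell_N$, and
\[
v_N+\dots+v_{N+n}\le n/2,\qquad v_{N-n}+\dots+v_N\le n/2\qquad\text{for all }n\ge0.
\]

\begin{lemma}\label{regular}
Let $R\geq1$. Every interval of positive integers of a suitable length $O(R)$ contains a regular index. If $R$ is large, there is a regular $N\ge p^{R-4}$ such that $g_N$ has no zero in $\D$.
\end{lemma}

\begin{proof}
Let $s_0\in\Z_p$ be nearest to a generic point, so that $v_j\le v(s_0-j)$. Let $k$ be minimal with $p^k>4pR$. Take $N\equiv\epsilon\bmod2$ with $2(N-s_0)\equiv\pm1\bmod p^k$. The condition $\ell_{N+1}>\ell_N$ fails only if $a=1$ and $p\mid d_{N+1}$. One of the two signs avoids this.

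In each of the two sums, the numbers $2(j-s_0)$ are congruent modulo $p^k$, up to sign, to positive odd numbers $\le2n+1$. These are distinct, except that $1$ may be repeated. At most $2n/(p^k-1)$ of them are divisible by $p^k$, and none is if $2n+1<p^k$. So the sum is at most
\[
v((2n+1)!)-v(n!)+2nR/(p^k-1),
\]
where the last term is absent if $2n+1<p^k$. When present, it is at most $n/2p\le v(n!)$. Finally $v((2n+1)!)\le n/2$.

For the second claim, take regular indices in $[p^{R-4},2p^{R-4}]$ and in $[p^{R-2},2p^{R-2}]$. The zeros of $g_N$ lie in $(N/2,pN)$. For our two indices, these intervals are disjoint and lie in $[1,p^R]$. But $\D$ contains at most one integer of $[1,p^R]$.
\end{proof}

\begin{lemma}\label{vertex}
Let $N$ be regular and $s$ generic. There is a rational number $\nu_N=v(c_N(s))+O(1)$ such that, for all $S$,
\begin{equation}\label{dom}
v(U_S(s))\ge v(g_N(s))+(m(S)-N)\nu_N+\tfrac14\sum_qq.
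\end{equation}
If $g_N$ has no zero in $\D$, this holds for all $s\in\D$. For large $N$ we have $\nu_N\ge N/4$.
\end{lemma}

\begin{proof}
Take $\nu_N=\frac12(\ell_N+\ell_{N+1})+v(c_N(s))-e_N$. Combine \eqref{slop}, \eqref{additive} and Lemma~\ref{loss}(i). A height $q$ costs at most $q-1$. Since $1\le\ell_{N+1}-\ell_N\le a\le p-2$, we have $\delta_q\ge0$ and $\delta_1\ge1$. So the net contribution of the height is at least $(q-1+\delta_q)/2\ge q/4$.

The second claim is the maximum principle on $\D$. For the third, $S=S_0$ gives $N\nu_N\ge\gamma_N$, and we use \eqref{eineq}.
\end{proof}

We also count $N=i_0-1$ as regular, with $\nu_N=-2$, and with $g_N$, $d_N$ and $c_0$ read as $1$, $0$ and $1$. Then \eqref{dom} holds by Lemma~\ref{gauss}.

The next proposition bounds the cancellation in $\tau$. It is the only step of this section that uses the Galois side.

\begin{prop}\label{lower}
\begin{enumerate}
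\item[(i)] If $R\ge1$, $s\in\D$ is generic and $v(\alpha)>0$, then
\[
\|\tau\|\ge p^{-O(R^5)}\max_m|g_mt^m|.
\]
\item[(ii)] The only common zeros of $\tau(t)$ and $\tau(-t)$ are the base points. At those over $j$, both curves have multiplicity $D_j$, and they have no common tangent.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N<N'$ be regular, and let $s\notin\Q$ be a point at which \eqref{dom} holds for both. Deform $U$ to $U\diag(x^{d_i})$, for $0<|x|\le p^{1/(8p)}$. An index of height $q$ has $|d_i-d_N|\le pq$. So by \eqref{dom}, the term $S_N$ of the deformed series strictly dominates on the circle $v(\alpha)=\nu_N+d_Nv(x)$. The same holds for $N'$.

Hence exactly $N'-N$ eigenvalues $\alpha_i$, $N<i\le N'$, lie between the two circles. By Weierstrass preparation, their symmetric functions are analytic in $x$. Put
\[
\rho(s,x)=\prod_{N<i<i'\le N'}\frac{\alpha_i+\alpha_{i'}}{x^{d_i}c_i(s)}.
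\]
Since $a\ge1$, the $d_i$ are strictly increasing. So $\alpha_i\sim x^{d_i}U_{S_i}/U_{S_{i-1}}$ as $x\to0$. Thus $\rho$ is analytic at $x=0$, and $|\rho(s,0)|=1$.

We claim that
\begin{equation}\label{const}
|\rho(s,x)|=|\rho(s,1)|\qquad\text{for all }x\in1+p\Z_p.
\end{equation}
Let $\psi$ be the $I$-automorphism of $\cH$ given by left translation by $\diag(1,x)$ on functions with values in $\cO l$, and by the identity on those with values in $\cO l'$. Modulo $p$, the map $\psi-1$ is locally nilpotent and kills $\bar L$. So $\psi_y=1+y(\psi-1)$ is an automorphism for every $|y|\le1$. Replacing $\Pi$ by $\psi_y^{-1}\Pi\psi_y$ gives a test representation in which $T$ still acts on $\sigma$ by $1$.

This replacement multiplies $U$ by a diagonal matrix with entries in $1+p\cO\langle y\rangle$. The entries are $1$ for $y=0$, and $\xi(x)x^{d_i}$ for $y=1$. The corresponding product $\prod(\alpha_i+\alpha_{i'})$ is analytic on $|y|\le1$. Suppose that it vanishes at some $y$. At most one eigenvalue is a unit, by Proposition~\ref{cong}. So there are eigenvalues $\alpha$ and $-\alpha$ of positive slope. By Proposition~\ref{link}, both $V(\kappa,\alpha)$ and $V(\kappa,-\alpha)=V(\kappa,\alpha)\otimes\mu_{-1}$ reduce to $(\omega^{a+1}\oplus1)\otimes\omega^b$. This is impossible. So the product has constant absolute value in $y$, which proves \eqref{const}.

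(i) Take consecutive regular indices with $\nu_N\le v(\alpha)\le\nu_{N'}$. Then $N'-N=O(R)$. By \eqref{ci}, $v(c_{i+1})-v(c_i)=O(R)$. So $\nu_{N'}$ and the $v(c_i)$ with $N<i\le N'$ all equal $\nu_N+O(R^2)$. For $1\le|x|\le p^{1/(8p)}$, each factor of $\rho$ therefore has valuation at least $-O(R^2)$. Hence $|\rho|\le p^{O(R^4)}$.

Since $|\rho(s,0)|=1$, the function $\rho$ has $n=O(R^4)$ zeros in $|x|\le1$. On that disc $|\rho|\ge|Q|$, where $Q$ is the monic polynomial with these zeros. The $n$-th difference of $Q$ along $1,1+p,\dots,1+np$ is $p^nn!$. So $v(\rho)\le2n$ at one of these points. By \eqref{const}, $v(\rho(s,1))\le O(R^4)$.

Now put $x=1$. It follows that $v((\alpha_i+\alpha_{i'})t)\le O(R^4)$ for all $i,i'$, including $i=i'$. So for one choice of sign, all the factors $1\pm\alpha_it$ have valuation at most $O(R^4)$. For that sign,
\[
|\tau(\pm t)|=|g_Nt^N|\prod_{N<i\le N'}|1\pm\alpha_it|\ge p^{-O(R^5)}|g_Nt^N|.
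\]
By \eqref{dom}, $\max_m|g_mt^m|$ is attained in $[N,N']$. So it is at most $p^{O(R^3)}|g_Nt^N|$.

(ii) Fix $s_0$ and a small disc $\D\ni s_0$. Take $N=i_0-1$, and let $N'$ be a large regular index such that $g_{N'}$ has no zero in $\D$. Then $g_1\cdots g_{N'-1}\rho$ is analytic on $\D\times\{|x|\le1\}$.

Since $|\rho(s,0)|=1$, the function $\rho$ does not vanish along the divisor $s=s_0$. So there is $x\in1+p\Z_p$ such that $\rho(\cdot,x)$ has order $\le0$ at $s_0$. By \eqref{const}, the same holds for $\rho(\cdot,1)$.

Consider the resultant $\prod_{i,i'}(\alpha_i+\alpha_{i'})$ at $x=1$. The product of the $\alpha_i$ has no zero on $\D$. So the order of the resultant at $s_0$ is at most $2\sum_m\mathrm{ord}_{s_0}g_m$. This equals $2D_j^2$ if $s_0=j\ge1$, and $0$ otherwise.

On the other hand, this order is the sum of the intersection numbers of the two curves at the points over $s_0$ with $v(\alpha)<\nu_{N'}$. Each of the two base points contributes at least $D_j^2$. Equality holds only if both multiplicities are $D_j$ and there is no common tangent. As $\nu_{N'}$ can be made arbitrarily large, (ii) follows.
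\end{proof}

Fix an error series and put $\phi=|\cE|/\|\tau\|$. By (E1) and Proposition~\ref{lower}(ii), $\phi$ is defined off the base points and is bounded near each of them.

\begin{lemma}\label{max}
Let $0<\nu<\nu'$ and $\delta\ge0$ be rational, and let $\Omega=\D\times\{\nu\le v(\alpha)\le\nu'\}$. The supremum of $|\alpha|^\delta\phi$ on $\Omega$ equals its supremum over the points where $s$ is generic or $v(\alpha)\in\{\nu,\nu'\}$.
\end{lemma}

\begin{proof}
Let $P\in\Omega$ not be a base point. By symmetry, assume that $\zeta=\tau(-t)/\tau(t)$ is integral at $P$. Let $Y$ be the normalization of the curve $\tau(-t)=\zeta\tau(t)$ in $\Omega$. On $Y$ we have $\phi=|\cE/\tau|$. The function $\cE/\tau$ is locally bounded, hence analytic. So a power of $|\alpha|^\delta\phi$ is the absolute value of an analytic function on the affinoid $Y$.

Its maximum is attained above every point of a dense open subset of some component of the reduction of $Y$. That component is a curve, and it is finite over the reduction of $\Omega$ \cite[6.3.5]{BoGR84}. The latter is the product of a line with two crossing lines. So one of the three coordinates is nonconstant on the component. Above its general point, either $s$ is generic or $v(\alpha)\in\{\nu,\nu'\}$.
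\end{proof}

\begin{proof}[Proof of Theorem~\ref{PL}]
Fix a rational $0<\nu<\frac12$. We show that $\phi\le p^{-\nu}$ whenever $v(\alpha)\ge\nu$.

This holds on the circle $v(\alpha)=\nu$, for all $s$. Indeed $\gamma_m\ge m/2$, so $\|\tau\|=1$ there, and (E2) applies. It also holds when $s$ is generic in the unit disc. In that case (E2) and Lemma~\ref{trop} give $|\cE|\le p^{-\nu}\max(|A|,|B|)$ for every error series, and hence $\|\tau\|=\max(|A|,|B|)$.

Next let $R$ be large. Let $\D$ be any disc of radius $p^{-R}$, and take $N$ as in the second part of Lemma~\ref{regular}. For generic $s\in\D$ we have $\phi\le p^{O(R^5)}$, by (E3) and Proposition~\ref{lower}(i). On $\D\times\{v(\alpha)=\nu_N\}$, the function $\|\tau\|=|g_Nt^N|$ is constant, so the same bound holds there. By Lemma~\ref{max} it holds for $\nu\le v(\alpha)\le\nu_N$. Since $\D$ was arbitrary,
\[
\phi\le p^{O(R^5)}\qquad\text{for }|s|\le1,\quad\nu\le v(\alpha)\le p^{R-4}/4.
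\]
Now apply Lemma~\ref{max} to the unit disc, with $\nu'=p^{R-4}/4$ and $\delta>0$. At any fixed point we get
\[
|\alpha|^\delta\phi\le\max\big(p^{-\nu},\ p^{O(R^5)-\delta p^{R-4}/4}\big).
\]
Let $R\to\infty$, and then let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compare} when $v(w)\ge1$]
Theorem~\ref{PL}, applied to the two error series of the reference choice, gives $\|\tau\|=\max(|A|,|B|)$. Applied to the other error series, it gives the inequality. By Proposition~\ref{lower}(ii), near a base point over $j$ the function $\max(|A|,|B|)$ is comparable to the $D_j$-th power of the distance. So the degree $D_j$ parts of $A$ and $B$ have no common factor, and $A/B$ extends to the blow-up.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

By Theorem~\ref{compare}, each $z_\bn$ is well defined, and the answer predicted by Theorem~\ref{main} is locally constant on the blow-up. By (F2) we may therefore assume that $h\notin\Z$.

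\smallskip\noindent\textbf{Cases 1 and 2.}
Choose $\epsilon$ with $a\ge1$. Let $F(\lambda)=\det(1-U/\alpha)$ for $\cH_{\sigma(\bn,\epsilon),\lambda}$. This is analytic on $|\lambda|=1$. Theorem~\ref{compare} applies at a point of every residue class. So $(-\lambda/\alpha)^{i_0-1}F(\lambda)/B$ is integral, with reduction $\overline{z_\bn}-f(\lambda)$. Hence $F$ has a zero $\lambda$ with $f(\bar\lambda)=\overline{z_\bn}$. Now \eqref{conclusion} gives the stated answer.

\smallskip\noindent\textbf{Case 3.}
We choose a weight $\sigma=\Sym^a\otimes\det^b$ as follows.
\begin{itemize}
\item If all $v(z_\bn)<0$, take $\sigma=\sigma((h_*,p-1),2)=\Sym^{h_*-1}$. It has $i_0=0$. If $a\ge1$, then $\sigma'=\sigma((1,h_*-1),2)$.
\item Otherwise take $\sigma=\sigma(\bn,1)$, with $\bn$ as in the theorem. Here $n_1<n_2$, since we are not in Case 2. If $a\ge1$, then $\sigma'=\sigma((n_1+1,n_2-1),2)$.
\end{itemize}
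We must show that $\pi(a,0,\omega^b)$ occurs in $LL(\Vb)$.

Let $\lambda$ run over the roots of unity of order prime to $p$. By Theorem~\ref{compare}, $\det(1-U/\alpha)$ for $\cH_{\sigma,\lambda}$ is a nonzero constant times $\lambda$ times a $1$-unit. If $a\ge1$, the pair attached to $\sigma'$ has $v(z)<0$ and $i_0=1$. So the determinant for $\cH_{\sigma',\lambda}$ is a nonzero constant times a $1$-unit.

Suppose $a=0$. The first determinant is analytic on $|\lambda|\le1$, so it has a zero with $|\lambda|<1$. For this $\lambda$, the element $\Pi$ exchanges $\bar l$ and $\bar l'$. So every irreducible subrepresentation of $\bar\cH$ contains $\sigma'$, with $T$ acting by $0$. Proposition~\ref{link} finishes this case.

Suppose $a\ge1$. Take $\cH=\cJ_\sigma\oplus\cJ_{\sigma'}$, with bases $l_1,l_1'$ and $l_2,l_2'$ as in \S\ref{hecke}. An integral matrix $M\in\mathrm{SL}_2$, viewed as a map $\langle l_1,l_2'\rangle\to\langle l_1',l_2\rangle$, defines an involution of $L$, and so a test representation. In it, $T$ acts on $\sigma$ by $M_{11}$, and on $\sigma'$ by $(M^{-1})_{22}=M_{11}$.

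Let $F(M)$ be $\det(1-U/\alpha)$, scaled to have supremum norm $1$ on $\mathrm{SL}_2$. For $M=\diag(\lambda,\lambda^{-1})$, the representation is $\cH_{\sigma,\lambda}\oplus\cH_{\sigma',\lambda}$. So $|F|$ is constant on the Teichm\"uller points of the diagonal torus, and $F(-1)/F(1)\equiv-1$. In particular $\bar F$ is not constant. Since $\mathrm{SL}_2$ has only constant units, $\bar F$ has a nonempty zero divisor.

Every point of this divisor lifts to a zero of $F$. By Proposition~\ref{link} and the finite length of $LL(\Vb)$, the function $M_{11}$ takes finitely many values on the divisor. The fibres of $M_{11}$ are irreducible, so the divisor is a finite union of fibres. Hence $\bar F$ is not identically zero on the torus. By the constancy of $|F|$, it has no zero there at all. So the divisor is supported on $M_{11}=0$. Proposition~\ref{link} now shows that $\pi(a,0,\omega^b)$ occurs in $LL(\Vb)$. \qed

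\section{Examples}

\subsection{Small slopes}
\begin{proof}[Proof of Corollary~\ref{small}]
Put $\mathcal M=\max(|1+g_2t^2|,|g_1t|)$. It vanishes only at the base points over $1$, where the two curves meet transversally. So it suffices to show that the tails of $A$ and $B$ are smaller than $\mathcal M$ at all other points. Put
\[
\delta=n_1+n_2+p-3-2v(\alpha)\ge n_1+n_2-2.
\]
By Lemma~\ref{toy} and \eqref{eineq}, every tail term except $g_3t^3$ has valuation at least $\min(\delta,1)$. For that term, write $g_3t^3=g_2t^2\cdot c_3t=g_1t\cdot c_2c_3t^2$. By \eqref{ci}, we have $v(c_3t)\ge1$ if $v(s-2)=0$, and $v(c_2c_3t^2)\ge\delta$ if $v(s-2)>0$.

Suppose $\delta<1$. Then $n_1=n_2=1$ and $v(\alpha)>1$. Up to units, $g_1=p(s-1)$ and $g_2=p(s-2)$. So $\mathcal M=\max(|g_1t|,|g_2t^2|)>1$. If $v(s-2)>0$, the zero of $c_3$ at $p+2$ gives $v(c_2c_3t^2)>0$. This settles the case.

Suppose $\delta\ge1$. The tails are at most $|p|\max(1,|g_1t|,|g_2t^2|)$, so we may assume $\mathcal M\le|p|$. Then $|g_2t^2|=1$, and \eqref{ci} gives
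\[
2v(g_1t)=v(c_1/c_2)\le1+2v(s-1).
\]
Thus $|s-1|\le p^{1/2}\mathcal M<1$. Since $g_2=-p^{h_1-1}(1+O(s-1))$, the number $r=\max(|s-1|,|1-p^{h_1-1}t^2|)$ is at most $p^{1/2}\mathcal M$. The tails are bounded by $|p|$ on the open bidiscs $r<1$, and they vanish at the centres by Lemma~\ref{toy}. So they are at most $|p|r<\mathcal M$.
\end{proof}

\subsection{Slope $2$}
Put $y=s-1$. Then
\[
c_1=p^{n_1}\binom y{n_1}\Big/\binom{py+n_2}{n_1},\qquad c_2=p^{n_2}\binom{y-1}{n_2}\Big/\binom{py+n_1-1}{n_2}.
\]
Let $k=6+(p-1)y$ with $y\ge1$, and $v(\alpha)=2$. Any pair other than $(1,4)$ and $(2,3)$ has $n_1\ge5$, and so $v(z_\bn)<0$. These two pairs give $z_1$ and $z_2$ of the introduction. We may replace $\alpha$ by $a_p$, since $v(a_p-\alpha)=3+(p-1)y$. This proves \eqref{slope2}.

As a check, let $k\equiv5\bmod(p-1)$ and $k\equiv3\bmod p$, with $k\ge3p+4$ and $v(a_p)=2$. The pair $(2,2)$ has $y\equiv2\bmod p$, and Case 2 gives
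\[
\lambda+\lambda^{-1}\equiv\frac{a_p}{p^2}-\frac{p(k-2p-3)}{2a_p}.
\]
This agrees with the corresponding case of \cite[Theorem~1.1]{GM26}.

\subsection{The boundary of weight space}
\begin{cor}
Let $v(w)<1$, and suppose that $\Vb$ is reducible. Then $v(\alpha)/v(w)$ lies in $\frac12\Z$. It lies in $\Z$ unless inertia acts on $\Vb$ by scalars.
\end{cor}

\begin{proof}
Take $\bn$ as in Case 1 or Case 2, and put $\nu=v(\alpha)/v(w)$. Let $\varphi$ be as in the proof of Lemma~\ref{trop}. Any two minimizers of $\varphi$ differ by at most $2$.

In Case 1, the $e_i$ are nondecreasing. Since $|A|=|B|$, there are at least two minimizers. So $\nu$ is one of the $e_i$.

In Case 2, we have $e_{m+1}\le e_m$ for odd $m$, so a unique minimizer would be even. It would give $|A|>|B|$. Hence there are two minimizers, and $2\nu\in\Z$.
\end{proof}

\begin{thebibliography}{[LTXZ23]}
\bibitem[Ars17]{Ars17} B. Arsovski, \textit{On the reductions of certain two-dimensional crystabelline representations}, arXiv:1711.03054.
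\bibitem[Ars21]{Ars21} B. Arsovski, \textit{On the reductions of certain two-dimensional crystalline representations}, Doc. Math. \textbf{26} (2021).
\bibitem[BP19]{BP19} J. Bergdall and R. Pollack, \textit{Slopes of modular forms and the ghost conjecture}, Int. Math. Res. Not. (2019).
\bibitem[Ber10]{Ber10} L. Berger, \textit{Repr\'esentations modulaires de $\mathrm{GL}_2(\Q_p)$ et repr\'esentations galoisiennes de dimension 2}, Ast\'erisque \textbf{330} (2010), 263--279.
\bibitem[BLZ04]{BLZ04} L. Berger, H. Li and H. J. Zhu, \textit{Construction of some families of 2-dimensional crystalline representations}, Math. Ann. \textbf{329} (2004), 365--377.
\bibitem[BG15]{BG15} S. Bhattacharya and E. Ghate, \textit{Reductions of Galois representations for slopes in $(1,2)$}, Doc. Math. \textbf{20} (2015), 943--987.
\bibitem[BGR18]{BGR18} S. Bhattacharya, E. Ghate and S. Rozensztajn, \textit{Reductions of Galois representations of slope 1}, J. Algebra \textbf{508} (2018), 98--156.
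\bibitem[BGV26]{BGV26} S. Bhattacharya, E. Ghate and R. Vangala, \textit{Reductions of crystalline representations of fractional slope $<p-1$}, arXiv:2607.00930.
\bibitem[BoGR84]{BoGR84} S. Bosch, U. G\"untzer and R. Remmert, \textit{Non-Archimedean analysis}, Springer, 1984.
\bibitem[Bre03]{Bre03} C. Breuil, \textit{Sur quelques repr\'esentations modulaires et $p$-adiques de $\mathrm{GL}_2(\Q_p)$. II}, J. Inst. Math. Jussieu \textbf{2} (2003), 23--58.
\bibitem[BG09]{BG09} K. Buzzard and T. Gee, \textit{Explicit reduction modulo $p$ of certain two-dimensional crystalline representations}, Int. Math. Res. Not. (2009), 2303--2317.
\bibitem[BG13]{BG13} K. Buzzard and T. Gee, \textit{Explicit reduction modulo $p$ of certain 2-dimensional crystalline representations, II}, Bull. Lond. Math. Soc. \textbf{45} (2013), 779--788.
\bibitem[Che13]{Che13} G. Chenevier, \textit{Sur la densit\'e des repr\'esentations cristallines de $\mathrm{Gal}(\overline\Q_p/\Q_p)$}, Math. Ann. \textbf{355} (2013), 1469--1525.
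\bibitem[CGY21]{CGY21} A. Chitrao, E. Ghate and S. Yasuda, \textit{Semi-stable representations as limits of crystalline representations}, arXiv:2109.13676.
\bibitem[Col08]{Col08} P. Colmez, \textit{Repr\'esentations triangulines de dimension 2}, Ast\'erisque \textbf{319} (2008), 213--258.
\bibitem[Col10]{Col10} P. Colmez, \textit{La s\'erie principale unitaire de $\mathrm{GL}_2(\Q_p)$}, Ast\'erisque \textbf{330} (2010), 213--262.
\bibitem[Edi92]{Edi92} B. Edixhoven, \textit{The weight in Serre's conjectures on modular forms}, Invent. Math. \textbf{109} (1992), 563--594.
\bibitem[Gha22]{Gha22} E. Ghate, \textit{Zig-zag for Galois representations}, arXiv:2211.12114.
\bibitem[GM26]{GM26} E. Ghate and S. Majumder, \textit{Reductions of Galois representations of slope 2}, arXiv:2610.19293.
\bibitem[GR25]{GR25} E. Ghate and V. Rai, \textit{Reductions of Galois representations of slope $\frac32$}, Kyoto J. Math. \textbf{65} (2025), 595--636.
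\bibitem[Glo78]{Glo78} D. J. Glover, \textit{A study of certain modular representations}, J. Algebra \textbf{51} (1978), 425--475.
\bibitem[KL10]{KL10} K. Kedlaya and R. Liu, \textit{On families of $(\varphi,\Gamma)$-modules}, Algebra Number Theory \textbf{4} (2010), 943--967.
\bibitem[LTXZ23]{LTXZ23} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \textit{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.
\bibitem[LWX17]{LWX17} R. Liu, D. Wan and L. Xiao, \textit{The eigencurve over the boundary of weight space}, Duke Math. J. \textbf{166} (2017), 1739--1787.
\bibitem[NP25]{NP25} E. Nagel and A. Pande, \textit{Reductions of modular Galois representations of slope $(2,3)$}, Ramanujan J. \textbf{67} (2025), Paper No. 70.
\bibitem[Nek03]{Nek03} N. Nekrasov, \textit{Seiberg--Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. \textbf{7} (2003), 831--864.
\bibitem[Pas10]{Pas10} V. Pa\v sk\=unas, \textit{Admissible unitary completions of locally $\Q_p$-rational representations of $\mathrm{GL}_2(F)$}, Represent. Theory \textbf{14} (2010), 324--354.
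\bibitem[Wan26]{Wan26} L. Wang, \textit{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.
\end{thebibliography}
\end{document}
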